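# Period and index of locally trivial torsors of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract**

By a theorem of Cassels, period and index agree for elements of the Tate–Shafarevich group of an elliptic curve over a number field. We show that this fails in dimension two: every pair with $P\mid I\mid P^2$ is the period and index of a locally trivial torsor of an abelian surface over some number field. For even $P$ we construct, in higher dimension, a locally trivial torsor of period $P$ whose index is divisible by $2P^2$. We then prove that the Brauer–Manin obstruction never forces a larger index. Under Colliot-Thélène's conjecture on zero-cycles, the largest index of a locally trivial torsor of period $P$ over any given number field is therefore $P^2$ for odd $P$ and $2P^2$ for even $P$.

**Contents**

1. Introduction
2. Lower Bounds
   - 2.1 Dimension two
   - 2.2 Even period
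   - 2.3 Construction of the torsors
3. Upper Bound

## 1 Introduction

Let $k$ be a number field, let $A$ be an abelian variety of dimension $g$ over $k$, and let $T$ be a torsor of $A$. The **period** $P$ of $T$ is the order of its class in $H^1(k,A)$. The **index** $I$ is the greatest common divisor of the degrees of the finite extensions of $k$ over which $T$ has a point. Lang and Tate [12] showed that $P\mid I\mid P^{2g}$. In this paper, we study the index when $T$ is **locally trivial**, that is, when its class lies in the Tate–Shafarevich group $\text{Ш}(A/k)$.

When $g=1$, Cassels [4] proved that $I=P$ for locally trivial torsors. The hypothesis is needed: Clark and Sharif [6] realized every pair $P\mid I\mid P^2$ by a genus one curve over a number field. When $g\geq2$, much less is known. Clark [5, Theorem 1] constructed torsors of prime period $p$ and index at least $p^g$, but their index is already large over a completion of $k$. He also showed [5, Theorem 3] that a locally trivial torsor is split by an extension of degree at most $g!P^g$, provided that $A$ has a principal polarization given by a symmetric line bundle over $k$. Such bounds control the visibility dimension of elements of Ш; see Agashe and Stein [1]. To our knowledge, it has remained open whether the equality $I=P$ holds for locally trivial torsors in higher dimension. Our main result is that it does not.

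**Theorem 1.1.** Let $P_1,P_2$ be positive integers. There is a number field $k$, an elliptic curve $E_0$ over $k$, and $C_1,C_2\in\text{Ш}(E_0/k)$ of orders $P_1,P_2$, such that $C_1\times C_2$ has index $P_1P_2$.

Taking $P_1=P$ and $P_2=I/P$ gives the following.

**Corollary 1.2.** If $P\mid I\mid P^2$, there is a locally trivial torsor of an abelian surface over a number field with period $P$ and index $I$.

For odd $P$ and surfaces polarized as above, Clark's bound applied to each primary component gives $I\mid P^2$. So in that case Corollary 1.2 lists all the pairs that occur. For even period, the index can be larger still.

**Theorem 1.3.** For every even $P$, there is a locally trivial torsor of an abelian variety over a number field with period $P$ and index divisible by $2P^2$.

Put $P^*=P$ for odd $P$ and $P^*=2P$ for even $P$. Restriction of scalars moves these examples to any base field.

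**Corollary 1.4.** Over every number field, and in particular over $\mathbb Q$, there is for each $P$ a locally trivial torsor of an abelian variety with period $P$ and index divisible by $PP^*$.

In the last section we turn to upper bounds. One might expect the index to keep growing with $g$. The Brauer–Manin obstruction does not allow for this.

**Theorem 1.5.** Let $T$ be a locally trivial torsor of period $P$ of an abelian variety over a number field $k$. There is a family $(z_v)$ of zero-cycles of degree $PP^*$ on the varieties $T_{k_v}$ that is orthogonal to $\operatorname{Br}T$.

Colliot-Thélène's conjecture on zero-cycles ([7]; conjecture (E) in [18]) predicts that if a smooth projective variety has a family of local zero-cycles of degree $d$ orthogonal to its Brauer group, then its index divides $d$.

**Corollary 1.6.** Assume this conjecture for torsors of abelian varieties. Then every locally trivial torsor of period $P$ has index dividing $PP^*$, and this value is attained for every $P$ over every number field.

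Corollary 1.6 is the only conditional result in the paper. The fields in Theorems 1.1 and 1.3 are not explicit, and we do not obtain an example of dimension two over $\mathbb Q$.

The torsors in Theorem 1.1 are twists by torsion translations, as in [12]. To bound their index from below, we use the cup product of two unramified classes, which is an ideal class, and take its Artin symbol. Such products were studied by McCallum and Sharifi [13] and by Bleher et al. [3], and they appear in Kim's arithmetic Chern–Simons theory [11]. We obtain the unramified classes by specializing étale covers of a curve, a standard method for constructing class groups (see [2]). The extra factor $2$ in Theorem 1.3 has the same source as the phenomenon found by Poonen and Stoll [17]: a symplectic Galois module need not have an invariant quadratic form.

All cohomology is étale. A prime means a finite place. If $\Sigma$ is a set of primes of a number field, we also write $\Sigma$ for the primes above them in a finite extension.

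## 2 Lower Bounds

Throughout this section, $n$ is a positive integer divisible by $4$, and
$$N=n^4,\qquad M=n^8.$$
Fix a primitive $N$-th root of unity $\zeta$. For $r\mid N$, we identify $\mathbb Z/r$ with $\mu_r$ by means of $\zeta^{N/r}$.

Let $X$ be a smooth projective connected curve over $\overline{\mathbb Q}$, and fix a point $e\in X$. Let $W$ be a locally constant sheaf of finite free $\mathbb Z/N$-modules on $X$, with a bilinear form $\omega:W\times W\to\mathbb Z/N$. The group $H^2(X,\mu_N)\simeq\mathbb Z/N$ is generated by the class $\operatorname{cl}(e)$. For $\alpha,\beta\in H^1(X,W)$, define $(\alpha,\beta)\in\mathbb Z/N$ by
$$\omega(\alpha\cup\beta)=(\alpha,\beta)\operatorname{cl}(e).$$

When $\omega$ is perfect and alternating, we need one more invariant. It is defined for such a pair $(W,\omega)$ on any connected scheme $S$. Choose a quadratic form $Q$ with polar form $\omega$ on a stalk of $W/2W$. For $\gamma\in\pi_1(S)$, the function $Q\circ\gamma^{-1}-Q$ is linear, so it equals $\omega(c_\gamma,\cdot)$ for a unique $c_\gamma$. The cocycle $c$ defines a class
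$$\operatorname{wu}(W)\in H^1(S,W/2W).$$
This class is compatible with pullback. It vanishes if and only if some choice of $Q$ is invariant. The next lemma is a case of a formula of Poonen and Rains [16].

**Lemma 2.1.** For every $z\in H^1(S,W/2W)$, one has $\omega(z\cup z)=\omega(\operatorname{wu}(W)\cup z)$.

**Proof:** Represent $z$ by a cocycle on $\pi_1(S)$. From $z_{\gamma\delta}=z_\gamma+\gamma z_\delta$ we get
$$Q(z_{\gamma\delta})=Q(z_\gamma)+Q(z_\delta)+\omega(c_\gamma,\gamma z_\delta)+\omega(z_\gamma,\gamma z_\delta).$$
So the two cup products differ by the coboundary of $Q\circ z$. ∎

Both lower bounds come from the following theorem.

**Theorem 2.2.** Let $(X,W,\omega)$ be as above. There is a number field $k$, which may be taken to contain any given number field, an abelian variety $A$ over $k$, and a homomorphism
$$H^1(X,W)\to\text{Ш}(A/k)[n],\qquad\alpha\mapsto T_\alpha,$$
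such that the following hold whenever $T_\alpha$ has a point over an extension of $k$ of degree $d$.

1. $n^2$ divides $d\cdot(\alpha,\alpha)$.
2. Suppose $\omega$ is perfect and alternating, and $\nu\in H^1(X,W)$ reduces to $\operatorname{wu}(W)$. Then $n$ divides $d\cdot(\nu,\alpha)$, and
$$\frac{d\cdot(\alpha,\alpha)}{n^2}\equiv\frac{d\cdot(\nu,\alpha)}{n}\pmod 2.$$

If $W=(\mathbb Z/N)^m$ is constant, one can take $A=E_0^m$ for an elliptic curve $E_0$, and
$$T_{(\beta_1,\ldots,\beta_m)}=C_{\beta_1}\times\cdots\times C_{\beta_m}$$
for a homomorphism $\beta\mapsto C_\beta$ from $H^1(X,\mathbb Z/N)$ to $\text{Ш}(E_0/k)$. For $s\mid n$, the curve $C_{s\beta}$ is then split by a cyclic extension of degree dividing $n/s$.

We give the applications first, and prove the theorem in Section 2.3.

### 2.1 Dimension two

**Proof of Theorem 1.1:** Choose $n$ divisible by $4$, $P_1$ and $P_2$. Let $X$ have genus one, and take
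$$W=(\mathbb Z/N)^2,\qquad\omega\big((x_1,x_2),(y_1,y_2)\big)=x_1y_2.$$
By Poincaré duality there are $a_1,a_2\in H^1(X,\mathbb Z/N)$ with $a_1\cup a_2=\operatorname{cl}(e)$. For $\alpha=(s_1a_1,s_2a_2)$ we have $(\alpha,\alpha)=s_1s_2$. So if an extension of degree $d$ splits both $C_{s_1a_1}$ and $C_{s_2a_2}$, Theorem 2.2 gives
$$n^2\mid ds_1s_2.\tag{2.1}$$

Put $C_i=C_{(n/P_i)a_i}$. By (2.1), every extension splitting $C_1\times C_2$ has degree divisible by $P_1P_2$. On the other hand, $C_i$ is split by a cyclic extension of degree dividing $P_i$, and the compositum of these two fields has degree dividing $P_1P_2$. Hence the index is $P_1P_2$.

The order of $C_1$ divides $P_1$. Suppose $jC_1=0$. Apply (2.1) with $s_1=jn/P_1$ and $s_2=1$ to a splitting field of $C_{a_2}$ of degree dividing $n$. This gives $P_1\mid j$. The same argument applies to $C_2$. ∎

### 2.2 Even period

**Proof of Theorem 1.3:** Choose $n$ divisible by $4$ and $P$. Let $X$ have genus at least two, and large enough that $\pi_1(X)$ surjects onto $\operatorname{Sp}_4(\mathbb Z/N)$. Let $W$ be the resulting sheaf of rank four, with its symplectic form $\omega$.

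For every prime $p\mid N$, the module $W/pW$ has no nonzero coinvariants, so $H^2(X,W/pW)=0$. By dévissage $H^2(X,rW)=0$ for all $r\mid N$. Therefore $H^1(X,W)\to H^1(X,W/rW)$ is surjective. In particular, $\operatorname{wu}(W)$ has a lift $\nu\in H^1(X,W)$.

We claim that $(a,a)$ is a unit for some $a\in H^1(X,W)$. By the surjectivity just proved, it is enough to find a class of nonzero square in $H^1(X,W/pW)$ for each $p\mid N$. This space is nonzero because $X$ has negative Euler characteristic, and the pairing on it is symmetric and perfect. That settles odd $p$.

For $p=2$, note that $\operatorname{Sp}_4(\mathbb F_2)$ is transitive on nonzero vectors. An invariant quadratic form would be constant on them, so $\omega$ would be constant on pairs of distinct nonzero vectors, which is false. Hence $\operatorname{wu}(W)\neq0$. Some class pairs nontrivially with $\operatorname{wu}(W)$, and it has nonzero square by Lemma 2.1. This proves the claim.

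Put $\alpha=(n/P)a$. Then $PT_\alpha=0$. If $jT_\alpha=0$, part 1 of Theorem 2.2 with $d=1$ gives $n^2\mid(jn/P)^2$, so $P\mid j$. Thus $T_\alpha$ has period $P$.

Suppose $T_\alpha$ has a point over an extension of degree $d$. Part 1 gives $P^2\mid d$, and part 2 reads
$$\frac d{P^2}\,(a,a)\equiv\frac dP\,(\nu,a)\pmod 2.$$
Here $(a,a)$ is odd and $d/P$ is even. Therefore $2P^2\mid d$. ∎

**Proof of Corollary 1.4:** Let $k_*$ be the given field. Take $T$ from Theorem 1.1 with $P_1=P_2=P$ if $P$ is odd, and from Theorem 1.3 if $P$ is even, over a field $k\supset k_*$. By Shapiro's lemma, $\operatorname{Res}_{k/k_*}T$ is a locally trivial torsor of period $P$. A point on it over an extension $L/k_*$ is a point of $T$ over $L\otimes_{k_*}k$, and so gives a zero-cycle of degree $[L:k_*]$ on $T$. Hence the index of $T$ divides $[L:k_*]$. ∎

### 2.3 Construction of the torsors

Consider the groups
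$$H=\{h\in(\mathbb Z/M)^\times\mid h\equiv1\bmod n\},\qquad H'=\{h\in H\mid h\equiv1\bmod N\}.$$
Since $4\mid n$, the group $H$ is cyclic of order $n^7$. Its subgroup $H'$ has index $n^3$ and order $N$.

The proof of Theorem 2.2 rests on three propositions. The first transfers the cup product on $X$ to a ring of $\Sigma$-integers.

**Proposition 2.3.** There is a number field $k_0\ni\zeta$, which may be taken to contain any given number field, and a finite set $\Sigma$ of primes of $k_0$ containing those dividing $n$, with the following property. Let $k_1/k_0$ be finite, and let $\mathfrak p\notin\Sigma$ be a prime of $k_1$. Then there exist

- a finite extension $k/k_1$ and a prime $\mathfrak P\mid\mathfrak p$ of residue degree one,
- a locally constant sheaf $\mathcal W$ of finite free $\mathbb Z/N$-modules over $R=\mathcal O_k[1/\Sigma]$, with a bilinear form $\omega$,
- a homomorphism $H^1(X,W)\to H^1(R,\mathcal W)$, written $\alpha\mapsto\tilde\alpha$,

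such that:

1. over the completion at each prime in $\Sigma$, the sheaf $\mathcal W$ is constant and every $\tilde\alpha$ vanishes;
2. $\omega(\tilde\alpha\cup\tilde\beta)=(\alpha,\beta)[\mathfrak P]$, where $[\mathfrak P]\in\operatorname{Pic}(R)/N\subset H^2(R,\mu_N)$;
3. if $\omega$ is perfect and alternating on $W$, it is so on $\mathcal W$, and $\tilde\nu$ reduces to $\operatorname{wu}(\mathcal W)$ whenever $\nu$ reduces to $\operatorname{wu}(W)$;
4. if $W=(\mathbb Z/N)^m$, then $\mathcal W=(\mathbb Z/N)^m$, and $\alpha\mapsto\tilde\alpha$ is given in each coordinate by the same homomorphism.

The second provides an elliptic curve with an isogeny whose fibers are everywhere unramified.

**Proposition 2.4.** Let $k_0$ be a number field and $\Sigma$ a finite set of primes containing those dividing $n$. There is a finite extension $k_1/k_0$, an elliptic curve $E$ over $k_1$, and a Galois stable cyclic subgroup $G\subset E$ of order $M$, such that:

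1. $E$ has good reduction outside $\Sigma$;
2. Galois acts on $G$ through a character $u$ with values in $H$, and $u(\operatorname{Frob}_{\mathfrak p})$ generates $H$ for some prime $\mathfrak p\notin\Sigma$;
3. over the completion at each prime in $\Sigma$, one has $(E,G)\simeq(\mathbb G_m/q^{M\mathbb Z},\langle q\rangle)$ for some $q$ in that completion with $0<|q|<1$.

To state the third, we fix these data. Take $k_0$ and $\Sigma$ from Proposition 2.3. Then take $k_1,E,G,\mathfrak p$ from Proposition 2.4. Finally take $k,\mathfrak P,\mathcal W$ from Proposition 2.3, and regard $E$ and $u$ as defined over $k$.

The field $k$ is totally imaginary. The character $u$ is unramified outside $\Sigma$ and trivial on the decomposition groups at $\Sigma$. Since $\mathfrak P$ has residue degree one over $\mathfrak p$, the element $u(\operatorname{Frob}_{\mathfrak P})$ generates $H$. Let $k'$ be the fixed field of $u^{-1}(H')$. It is cyclic of degree $n^3$ over $k$, and we choose $\sigma\in\operatorname{Gal}(k'/k)$ with
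$$u(\sigma)^{-1}\equiv1+n\pmod N.$$

For a finite étale $k$-algebra $K$, let $R_K$ be the integral closure of $R$ in $K$. For $r\mid N$, let
$$V_r(K)\subset H^1(R_K,\mathcal W/r\mathcal W)$$
be the subgroup of classes that vanish over the completion at every prime in $\Sigma$.

**Proposition 2.5.** There is an abelian variety $A$ over $k$ and an embedding $\mathcal W/n\mathcal W\hookrightarrow A$ with the following properties. Let $x\in V_N(k)$, and let $T_x\in H^1(k,A)$ be the image of $x$ mod $n$.

1. $T_x$ is locally trivial.
2. Suppose $T_x$ has a point over a finite extension $L/k$, and put $K=L\otimes_kk'$. Then there is $y\in V_N(K)$ that has the same image as $x$ in $V_n(K)$ and satisfies $\sigma y=(1+n)y$.

If $\mathcal W=(\mathbb Z/N)^m$, one can take $A=(E/nG)^m$, with the coordinatewise embedding given by $\mathbb Z/n\simeq G/nG$.

#### From the curve to a number field

**Proof of Proposition 2.3:** The group $H^1(X,W)$ is finite. Choose a finite étale cover $X'\to X$ on which $W$ becomes constant and all of these classes vanish. Choose a function $f:X\to\mathbb P^1$ with a simple pole at $e$, other poles being allowed. After adding a constant, we may assume that $f$ is unramified over $0$.

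Étale cohomology commutes with filtered limits of quasi-compact schemes along affine maps [14, III.1.16]. So for $k_0$ and $\Sigma$ large enough, $X$ has a smooth projective model $\mathcal X$ over $\mathcal O_{k_0}[1/\Sigma]$ to which $e$, $f$, $X'$, $W$, $\omega$ and all classes in $H^1(X,W)$ extend. Enlarging $k_0$ and $\Sigma$ further, we may assume that any given finite set of identities valid on $X$ or $X'$ holds on the model. We impose the following:

- the extension of classes is additive, and $\omega(\alpha\cup\beta)=(\alpha,\beta)\operatorname{cl}(e)$ in $H^2(\mathcal X,\mu_N)$ for all $\alpha,\beta$;
- the analogues of 3 and 4 hold on $\mathcal X$;
- on the model of $X'$, the sheaf is constant and all the classes vanish;
- $f:\mathcal X\to\mathbb P^1$ is finite, is étale along the section $e$, and sends $e$ to $\infty$;
- the fiber of $X'\to\mathbb P^1$ over $0$ consists of $k_0$-rational points.

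Now let $k_1$ and $\mathfrak p$ be given. By the Chinese remainder theorem, there is $t\in k_1$ that has valuation $-1$ at $\mathfrak p$, is integral at all other primes, and is as close to $0$ as we wish at the primes in $\Sigma$. By the implicit function theorem, we may assume that the fiber of $X'\to\mathbb P^1$ over $t$ splits into rational points over each completion at $\Sigma$.

View $t$ as a section of $\mathbb P^1$ over $R_1=\mathcal O_{k_1}[1/\Sigma]$. It meets the section $\infty$ only at $\mathfrak p$. Hence the finite $R_1$-scheme $Z=f^{-1}(t)$ meets $e$ only at the point $e(\mathfrak p)$. At this point $Z$ is étale over $R_1$, with trivial residue extension. Let $k$ be the function field of the component of $Z$ through $e(\mathfrak p)$. Normalizing this component gives a morphism
$$\xi:\operatorname{Spec}R\to\mathcal X.$$
Exactly one prime $\mathfrak P$ of $R$ maps to $e(\mathfrak p)$, and it is unramified of residue degree one over $\mathfrak p$. The divisor $e$ has local equation $1/f$, and $1/t$ is a uniformizer at $\mathfrak P$. Therefore $\xi^*e=\mathfrak P$ as divisors.

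Define $\mathcal W$, $\omega$ and $\tilde\alpha$ by pulling back along $\xi$. Statements 2, 3 and 4 follow by functoriality. Statement 1 holds because $\xi$ lifts to $X'$ over every completion at $\Sigma$. ∎

#### The elliptic curve

We use the following case of a theorem of Moret-Bailly [15, Théorème 1.3].

> Let $S$ be a finite set of primes of a number field $k_0$. Let $Y$ be a smooth separated scheme of finite type over $\mathcal O_{k_0}[1/S]$ that surjects onto the base and has geometrically irreducible generic fiber. For $v\in S$, let $\Omega_v\subset Y(k_{0,v})$ be nonempty and open. Then there is a finite extension $k_1/k_0$ in which every $v\in S$ splits completely, and a point of $Y(\mathcal O_{k_1}[1/S])$ whose image under every $k_0$-embedding $k_1\to k_{0,v}$, $v\in S$, lies in $\Omega_v$.

No condition is imposed at the infinite places, so the Skolem datum is incomplete, as [15] requires.

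**Proof of Proposition 2.4:** Let $Y_1(M)$ be the moduli scheme over $\mathbb Z[1/M]$ of elliptic curves with a point $\tau$ of exact order $M$. It is a smooth affine curve with geometrically irreducible fibers [10]. The group $H$ acts on it by multiplying $\tau$.

This action is free. Indeed, if $h\neq1$ has a fixed point, then an automorphism $\varepsilon\neq1$ of an elliptic curve sends $\tau$ to $h\tau$. One of
$$\varepsilon+1,\qquad\varepsilon^2+1,\qquad\varepsilon^2+\varepsilon+1,\qquad\varepsilon^2-\varepsilon+1$$
is zero, so the same expression in $h$ vanishes mod $M$. This is impossible, since $h\equiv1\bmod n$ and $n\geq4$.

So $Y=Y_1(M)/H$ is smooth, and the universal elliptic curve descends to $Y$ together with the subgroup $G=\langle\tau\rangle$. At any point of $Y$, the fiber of $Y_1(M)\to Y$ is an $H$-orbit of generators of $G$. Hence Galois acts on $G$ through $H$.

For $v\in\Sigma$, the Tate curves $(\mathbb G_m/q^{M\mathbb Z},q)$ define a nonconstant analytic map from the punctured unit disc in $k_{0,v}$ to $Y(k_{0,v})$. Let $\Omega_v$ be a nonempty open subset of its image.

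Next, choose a prime $\mathfrak r\notin\Sigma$ of large norm. Twist the reduction of $Y_1(M)$ at $\mathfrak r$ by a character sending Frobenius to a generator of $H$. By the Weil bound, the twist has a rational point. This gives a point of $Y$ over the residue field at which Frobenius acts on $G$ by a generator of $H$. Let $\Omega_{\mathfrak r}$ be the set of $\mathfrak r$-adic integral points of $Y$ reducing to it. This set is open, and it is nonempty by Hensel's lemma.

Apply Moret-Bailly's theorem with $S=\Sigma\cup\{\mathfrak r\}$. The resulting pair $(E,G)$ has all the required properties, with $\mathfrak p$ any prime above $\mathfrak r$. ∎

#### The torsors

**Proof of Proposition 2.5:** Let $F/k$ be the Galois extension cut out by $\mathcal W$, with group $\Gamma$. It is unramified outside $\Sigma$ and split at $\Sigma$. Regard $\mathcal W$ as a $\Gamma$-module, and choose a surjection $\Lambda\to\mathcal W$ from a free $\mathbb Z[\Gamma]$-module of finite rank. If $\mathcal W=(\mathbb Z/N)^m$, take $\Lambda=\mathbb Z^m$.

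The abelian variety $\Lambda\otimes E$ is a power of $\operatorname{Res}_{F/k}E_F$. It has an isogeny to $B=\Lambda\otimes(E/G)$ with kernel $\Lambda\otimes G$. The quotients
$$\Lambda\otimes G\to\mathcal W\otimes G\to(\mathcal W\otimes G)/n$$
determine a factorization
$$\Lambda\otimes E\to A'\to A\to B,$$
in which $A'\to B$ has kernel $\mathcal W\otimes G$ and $A\to B$ has kernel $(\mathcal W\otimes G)/n$. Fix a generator $\tau$ of $G$. Since $u\equiv1\bmod n$, it identifies the last kernel with $\mathcal W/n\mathcal W$.

These abelian varieties have good reduction outside $\Sigma$, and the isogenies extend to finite étale maps over $R$. Over a completion at $\Sigma$, the map $\Lambda\otimes E\to B$ is a power of
$$\mathbb G_m/q^{M\mathbb Z}\to\mathbb G_m/q^{\mathbb Z}.$$
So $A'\to B$ is surjective on points over every finite extension of such a completion.

For 1, the class $x$ vanishes at $\Sigma$ and at the infinite places. At any other prime, $T_x$ extends to a torsor of an abelian scheme over the local ring of integers. It is then trivial by Lang's theorem and Hensel's lemma.

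For 2, the exact sequence
$$B(L)\to H^1(L,\mathcal W/n\mathcal W)\to H^1(L,A)$$
shows that $x$ mod $n$ is the class of the fiber of $A\to B$ over some $b\in B(L)$. The point $b$ extends over $R_L$, so the fiber of $A'\to B$ over $b$ defines a class
$$\eta\in H^1(R_L,\mathcal W\otimes G).$$
This class reduces to $x$ mod $n$. It vanishes at $\Sigma$ by the surjectivity noted above.

We have $\mathcal W\otimes G=\mathcal W\otimes(G/NG)$, and $G/NG$ is constant over $k'$. So over $R_K$ we can write $\eta=y\otimes\tau$ with $y\in V_N(K)$. The class $\eta$ comes from $L$, so it is fixed by $\sigma$, while $\sigma\tau=u(\sigma)\tau$ in $G/NG$. Therefore
$$\sigma y=u(\sigma)^{-1}y=(1+n)y.\qquad∎$$

#### A pairing

Let $L/k$ be an extension of degree $d$, and put $K=L\otimes_kk'$. For $r\mid N$, the Kummer sequence gives
$$0\to\operatorname{Pic}(R_K)/r\to H^2(R_K,\mu_r)\to\operatorname{Br}(R_K).$$
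Since $K$ is totally imaginary, class field theory shows that $\operatorname{Br}(R_K)$ injects into the sum of the Brauer groups of the completions at $\Sigma$. Hence $\omega(x\cup y)$ lies in $\operatorname{Pic}(R_K)/r$ for all $x,y\in V_r(K)$.

The character $u$ is unramified outside $\Sigma$ and split at $\Sigma$, so it defines an Artin map $\operatorname{Pic}(R)\to H$. Consider the composite
$$\lambda:\operatorname{Pic}(R_K)\xrightarrow{\ N_{K/k}\ }\operatorname{Pic}(R)\to H.$$
The norm factors through $k'$, so $\lambda$ takes values in $H'$. We identify $H'$ with $\mathbb Z/N$ by means of the generator $u(\operatorname{Frob}_{\mathfrak P})^{n^3}$, and define
$$\langle x,y\rangle=\lambda\big(\omega(x\cup y)\big)\in\mathbb Z/r,\qquad x,y\in V_r(K).$$

These pairings are bilinear and compatible with reduction from level $r$ to a divisor of $r$. The norm is invariant under $\sigma$ and $\zeta\in k$, so
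$$\langle\sigma x,\sigma y\rangle=\langle x,y\rangle.\tag{2.2}$$
The norm of $\mathfrak PR_K$ is $\mathfrak P^{dn^3}$, so $\lambda(\mathfrak PR_K)=d$. By Proposition 2.3,
$$\langle\tilde\alpha,\tilde\beta\rangle=d\cdot(\alpha,\beta)\qquad\text{for all }\alpha,\beta\in H^1(X,W).\tag{2.3}$$

**Proof of Theorem 2.2:** Let $A$ be as in Proposition 2.5, and put $T_\alpha=T_{\tilde\alpha}$. This defines a homomorphism to $\text{Ш}(A/k)[n]$. For constant $W$, take $E_0=E/nG$. The curve $C_{s\beta}$ is split by the field cut out by the character $s\tilde\beta$ mod $n$, which has order dividing $n/s$. This proves the last assertion of the theorem.

Suppose $T_\alpha$ has a point over $L$. Put $x=\tilde\alpha$, and let $y$ be given by Proposition 2.5. If $x'\in V_N(K)$ is fixed by $\sigma$, then (2.2) gives $\langle x',y\rangle=(1+n)\langle x',y\rangle$ in $\mathbb Z/n^4$, and likewise in the other order. Thus
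$$\langle x',y\rangle\equiv\langle y,x'\rangle\equiv0\pmod{n^3}.\tag{2.4}$$
Similarly $n(n+2)\langle y,y\rangle=0$. As $4\mid n$, the integer $(n+2)/2$ is prime to $n$. So $\langle y,y\rangle$ is divisible by $n^3/2$, and hence by $2n^2$. Combining this with (2.3) and (2.4), we obtain
$$\langle x-y,x-y\rangle\equiv d\cdot(\alpha,\alpha)\pmod{2n^2}.\tag{2.5}$$

Now use the exact sequence
$$0\to\mathcal W/n^3\mathcal W\xrightarrow{\ n\ }\mathcal W\to\mathcal W/n\mathcal W\to0.$$
Since $x-y$ vanishes mod $n$, it is the image of some $z\in H^1(R_K,\mathcal W/n^3\mathcal W)$. Over a completion at $\Sigma$ these sheaves are constant, so the first map is injective on $H^1$. Therefore $z\in V_{n^3}(K)$. The reduction of $x-y$ mod $n^3$ is $nz$, so (2.5) becomes
$$n^2\langle z,z\rangle\equiv d\cdot(\alpha,\alpha)\pmod{2n^2}.\tag{2.6}$$
This proves part 1.

For part 2, Lemma 2.1 on each component of $\operatorname{Spec}R_K$ gives
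$$\langle z,z\rangle\equiv\langle\tilde\nu,z\rangle\pmod2.$$
By (2.3), and by (2.4) with $x'=\tilde\nu$,
$$n\langle\tilde\nu,z\rangle\equiv\langle\tilde\nu,x-y\rangle\equiv d\cdot(\nu,\alpha)\pmod{n^3}.$$
These two congruences and (2.6) prove part 2. ∎

## 3 Upper Bound

We build the cycles in Theorem 1.5 from self-maps of $T$ that are geometrically multiplication by an integer. The action of such maps on Brauer groups was used by Creutz and Viray [9] and by Creutz [8] to study rational points. We need the following form of the theorem of the cube.

**Lemma 3.1.** Let $A$ be an abelian variety over a field $K$ of characteristic zero, and let $\gamma\in H^2(A,\mu_\ell)$ vanish at the origin. For a $K$-scheme $S$ and $f,f'\in A(S)$, put
$$b(f,f')=(f+f')^*\gamma-f^*\gamma-f'^*\gamma\in H^2(S,\mu_\ell).$$
Then $b$ is biadditive.

**Proof:** Let $p_1,p_2,p_3$ be the projections of $A^3$. It suffices to show that
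$$\Delta=b(p_1+p_2,p_3)-b(p_1,p_3)-b(p_2,p_3)$$
vanishes. Let $\varepsilon_i$ be the endomorphism of $A^3$ that replaces the $i$-th coordinate by $0$. Then $\varepsilon_i^*\Delta=0$ for each $i$, so $\Delta$ is fixed by the idempotent $\Pi=\prod_i(1-\varepsilon_i^*)$.

By the Künneth formula, $\Pi$ kills $H^j(A^3_{\overline K},\mu_\ell)$ for $j\leq2$. The Hochschild–Serre spectral sequence then shows that $\Pi$ is nilpotent on $H^2(A^3,\mu_\ell)$. A nilpotent idempotent is zero. ∎

**Proof of Theorem 1.5:** Since $T$ has period $P$, there is a $k$-morphism $\rho:T\to A$ with $\rho(x+a)=\rho(x)+Pa$. For $j\in\{-1,0,1\}$, define
$$\varphi_j:T\to T,\qquad\varphi_j(x)=x+j\rho(x),$$
and put $m_j=1+jP$. If $P$ is even, let
$$(c_{-1},c_0,c_1)=(1+P,\ 2P^2-2,\ 1-P).$$
If $P$ is odd, let the $c_j$ be half of these numbers, which are then even. In both cases,
$$\sum c_j=PP^*,\qquad\sum c_jm_j=\sum c_j\binom{m_j}2=\sum c_j\,jm_j=0.\tag{3.1}$$

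Let $\gamma\in H^2(T,\mu_\ell)$. We claim that
$$\Theta=\sum c_j\varphi_j^*\gamma$$
comes from $H^2(k,\mu_\ell)$.

First extend scalars to $K=k(T)$. Use the generic point $x_0$ to identify $T_K$ with $A_K$. Then $\varphi_j(a)=m_ja+jw$, where $w=\rho(x_0)\in A(K)$. Write $\gamma_K$ as the sum of a constant class and a class $\gamma_0$ vanishing at the origin. By Lemma 3.1 applied to $\gamma_0$,
$$\varphi_j^*\gamma_0=m_j\gamma_0+\binom{m_j}2b(\mathrm{id},\mathrm{id})+jm_j\,b(\mathrm{id},w)+(jw)^*\gamma_0.$$
The last term is constant. By (3.1), the class $\Theta_K$ is therefore constant.

It follows that $\Theta$ vanishes in $H^2(T_{\overline k},\mu_\ell)$. By the Hochschild–Serre spectral sequence it defines a class in $H^1(k,H^1(T_{\overline k},\mu_\ell))$, and this class vanishes over $K$. Since $k$ is algebraically closed in $K$, the absolute Galois group of $K$ surjects onto that of $k$, so restriction is injective on this group. Hence the class is zero, which proves the claim.

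Choose a point $x_v\in T(k_v)$ for each place $v$, and put
$$z_v=\sum c_j[\varphi_j(x_v)].$$
This cycle has degree $PP^*$. Every element of $\operatorname{Br}T$ is the image of some $\gamma\in H^2(T,\mu_\ell)$ for some $\ell$. By the claim and global reciprocity,
$$\sum_v\operatorname{inv}_v\gamma(z_v)=\sum_v\operatorname{inv}_v\Theta(x_v)=0.\qquad∎$$

Corollary 1.6 follows from Theorem 1.5 and Corollary 1.4.

**Remark 3.2.** Creutz [8] proved that, for rational points on a torsor of an abelian variety, the algebraic Brauer group gives the whole Brauer–Manin obstruction. The algebraic Brauer group does not account for Theorem 1.1.

To see this, take $T=C_1\times C_2$ with $P_1=P_2=P>1$. The curve $E_0$ has multiplicative reduction at $\Sigma$, so it has no complex multiplication. Hence $\operatorname{NS}(T_{\overline k})\simeq\mathbb Z^3$ has trivial Galois action, and $H^1(k,\operatorname{Pic}T_{\overline k})$ is a quotient of $H^1(k,\operatorname{Pic}^0T_{\overline k})$. So $\varphi_1^*$ acts as multiplication by $1+P$ on algebraic Brauer classes modulo constants. The cycles
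$$(1+P)[x_v]-[\varphi_1(x_v)]$$
therefore have degree $P$ and are orthogonal to all algebraic Brauer classes, although $T$ has index $P^2$.
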